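\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\lk}{\mathrm{lk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Rational genus and triangulations of Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Turaev's function records the least rational genus of a knot in a given homology class. We show that its average value bounds the number of tetrahedra in a triangulation from below, with an asymptotically optimal constant. This determines the leading term of the triangulation complexity for $p/q$--surgery on any knot in $S^3$ with $p>q\ge1$, and for branched double covers of alternating links built from a bounded number of rational tangles. We also give a closed formula for Turaev's function on lens spaces.
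\end{abstract}

\section{Introduction}

Correction terms in Heegaard Floer homology carry information about the surfaces bounded by knots in a rational homology sphere $Y$. Following Calegari and Gordon \cite{CG}, the \emph{rational genus} $g_r(K)$ of $K\subset Y$ is the least value of $\max\{0,-\chi(F)\}/2n$, where $F$ is a connected oriented surface in the exterior of $K$ whose boundary is coherently oriented and meets a meridian $n>0$ times. For $a\in H_1(Y)$, put
$$\Theta(a)=\min_{[K]=a}2g_r(K),\qquad D(a)=\max_{\mathfrak s}\{d(Y,\mathfrak s+a)-d(Y,\mathfrak s)\}.$$
The first function goes back to Turaev \cite{Tu}. Ni and Wu \cite[Theorem 1.1]{NW} proved that
\begin{equation}\label{eq:NW}
1+\Theta(a)\ge D(a),
\end{equation}
and deduced that simple knots in lens spaces minimize genus, as Rasmussen \cite{Ras} had asked.

Greene and Ni \cite{GN} showed that these minimizers need not be unique. They also showed that on classes of order two, $\Theta$ measures the genus of one-sided surfaces, which Bredon and Wood \cite{BW} computed for lens spaces. Those surfaces have a second use. Let $c(Y)$ be the least number of tetrahedra in a triangulation of $Y$, and let $S(p,q)$ be the sum of the partial quotients of $p/q$. Matveev \cite{Mat} and Jaco and Rubinstein \cite{JRlay} conjectured that $c(L(p,q))=S(p,q)-3$ for $p>3$. Jaco, Rubinstein and Tillmann \cite{JRT} used one-sided surfaces to prove this for $L(2n,1)$ and some other families. Hobkirk and Spreer \cite{HS} recently treated $L(3n,1)$, using folded surfaces of order three \cite{Hob}.

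Each of these arguments rests on one class of small order. In this paper we use all classes at once. Let $\tau(Y)$ be the largest number of disjoint, pairwise non-parallel incompressible tori in $Y$.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there is a positive integer $m$ with the following property. If $Y$ is an irreducible rational homology sphere, then for some divisor $k$ of $m$,
$$\frac{6}{|kH_1(Y)|}\sum_{a\in kH_1(Y)}\big(1+\Theta(a)\big)\le(1+\epsilon)\,c(Y)+m\big(1+\tau(Y)\big).$$
\end{thm}

The constant $6$ is optimal, and the bound is asymptotically attained by large families of manifolds.

\begin{thm}\label{thm:surgery}
Let $K$ be any knot in $S^3$. For coprime $p>q\ge1$,
$$c\big(S^3_{\pm p/q}(K)\big)=(1+o(1))\,S(p,q)\qquad\text{as }p\to\infty,$$
uniformly in $q$.
\end{thm}

\begin{thm}\label{thm:alt}
Fix $N$. Let $L$ range over prime non-split links with a reduced alternating diagram obtained from a diagram with at most $N$ crossings by replacing crossings with rational tangles. If that alternating diagram has $n$ crossings, then the branched double cover satisfies
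$$c(\Sigma(L))=(1+o(1))\,n\qquad\text{as }n\to\infty.$$
\end{thm}

The closest earlier results on Dehn fillings are the following. Jaco, Rubinstein, Spreer and Tillmann \cite{JRST} found the complexity up to an additive constant for certain sequences of even fillings. Cha \cite{Cha} gave linear lower bounds for integral surgeries. Lackenby and Purcell \cite{LP} determined $c(L(p,q))$ up to a universal factor. Theorem~\ref{thm:surgery} has no parity condition, allows arbitrary continued fractions, and gives the leading constant.

To apply Theorem~\ref{thm:main} we need the values of $D$. Write $\psi(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part of $x$. Each crossing $e$ of an alternating diagram of $L$ has a class $[e]\in H_1(\Sigma(L))$, defined up to sign in Section~\ref{sect:alt}.

\begin{thm}\label{thm:formula}
If $L$ has a connected reduced alternating diagram, then
$$D(a)=\sum_e\psi\big(\lk(a,[e])\big)$$
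for every $a\in H_1(\Sigma(L))$. In particular, let $r_{i-1}=a_ir_i+r_{i+1}$, $0\le i\le l$, be the Euclidean algorithm for $(r_{-1},r_0)=(p,q)$. Under a suitable isomorphism $H_1(L(p,q))\cong\Z/p\Z$,
$$\Theta(x)=\max\Big\{0,\ \sum_{i=0}^la_i\,\psi\Big(\frac{xr_i}p\Big)-1\Big\}.$$
\end{thm}

The second formula is a closed form for the genus of every simple knot, for which Rasmussen \cite{Ras} gave an algorithm. For example, $L(18,5)$ and $x=5$ give $\Theta=\frac12$, the value for the dual of $18$--surgery on the $(-2,3,7)$--pretzel knot. The same remainders appear in the fibering criterion of Greene and Luecke \cite{GrL}.

We do not settle whether minimizers with $g_r<\frac12$ are unique. That question, raised in \cite{GN}, contains the Berge conjecture. We also do not obtain exact values of $c(Y)$, and the method says nothing about integer homology spheres.

Section~\ref{sect:alt} proves Theorem~\ref{thm:formula}. Section~\ref{sect:knots} builds a knot and a surface from a triangulation and a homology class, and Section~\ref{sect:avg} averages the genus of this surface. Section~\ref{sect:null} deals with homologically trivial edges and proves Theorem~\ref{thm:main}. Playing the number of such edges against their degrees is an idea from \cite{JRT}. Section~\ref{sect:fill} contains the applications.

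\section{Covers of alternating links}\label{sect:alt}

Let $G$ be a Tait graph of a connected reduced alternating diagram of $L$, and orient its edge set $E$. Let $\mathcal F,\mathcal C\subset\Z^E$ be the lattices of flows and of cuts. They are orthogonal complements. Let $\pi_{\mathcal F},\pi_{\mathcal C}$ be the orthogonal projections to their real spans, and put $u=(\frac12,\dots,\frac12)$.

We use the computation of Ozsv\'ath and Szab\'o \cite[Theorem 3.4]{OS} in the form given by Greene \cite{Gr}. Both $H_1(\Sigma(L))$ and the set of Spin$^c$ structures are identified with $\Z^E/(\mathcal F\oplus\mathcal C)$, compatibly with the action of the former on the latter. The linking form is $\pm\langle\pi_{\mathcal F}a,b\rangle$ modulo $1$. Every class has a representative $z\in\{0,1\}^E$, and for every such $z$,
$$\pm d([z])=\tfrac14\,\mathrm{rank}\,\mathcal F-\|\pi_{\mathcal F}(z-u)\|^2.$$
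The signs depend only on the orientation. They do not matter below, because $\psi$ is even. We let $[e]$ be the class of the basis vector $e$.

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Suppose that $z,z'\in\{0,1\}^E$ and $[z'-z]=a$. Put $y=z+\pi_{\mathcal F}(z'-z)$. Then $\pi_{\mathcal F}y=\pi_{\mathcal F}z'$, $\pi_{\mathcal C}y=\pi_{\mathcal C}z$, and $y\equiv\pi_{\mathcal F}a$ modulo $\Z^E$. Since $\|z-u\|^2=|E|/4$,
$$\|\pi_{\mathcal F}(z-u)\|^2-\|\pi_{\mathcal F}(z'-u)\|^2=\frac{|E|}4-\|y-u\|^2=\sum_ey_e(1-y_e)\le\sum_e\psi(y_e).$$
Equality holds if $y\in[0,1]^E$.

To achieve this, let $y$ be the fractional part of $\pi_{\mathcal F}a$. The affine spaces $y+\R\mathcal F$ and $y+\R\mathcal C$ contain the integer points $y-\pi_{\mathcal F}a$ and $y-\pi_{\mathcal F}a+a$, respectively. Both meet the unit cube, and both are defined by totally unimodular matrices. So they contain vertices $z$ and $z'$ of the cube. Then $[z'-z]=a$ and $z+\pi_{\mathcal F}(z'-z)=y$. This proves the first formula.

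In a lens space, a simple knot in the class $a$ has $1-\chi(F)/n=D(a)$ for a minimal surface $F$ \cite[Theorem 2.2 and Corollary 3.4]{NW}. Hence $\Theta=\max\{0,D-1\}$. The standard two-bridge diagram has twist regions with $a_0,\dots,a_l$ crossings. With suitable orientations, the crossings in region $i$ have a common class $e_i$, and the flow and cut relations read $e_{i-1}=a_ie_i+e_{i+1}$, where $e_{-1}=e_{l+1}=0$. Thus $e_i=r_ie_l$. Define $x$ by $\lk(a,e_l)=x/p$.
\end{proof}

A rational tangle in an alternating diagram corresponds to a two-terminal network in $G$. It is built from one edge by repeatedly adding an edge in series or in parallel.

\begin{lem}\label{lem:order}
If $e$ is the $j$th edge of such a network, then $[e]$ has order at least $\sqrt{j-1}$.
\end{lem}

\begin{proof}
The vector $x=\pi_{\mathcal F}e$ is a flow and $x-e$ lies in $\R\mathcal C$. So $x$ satisfies both Kirchhoff laws on the network formed by the first $j-1$ edges. There it is a multiple of the current produced by a unit voltage across the terminals, which by induction is nonzero on every edge.

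If $e$ is added in series, the total current is $\pm\|\pi_{\mathcal F}e\|^2$. If it is added in parallel, the voltage is $\pm\|\pi_{\mathcal C}e\|^2$. Neither vanishes, since $G$ has no bridges or loops. So $x$ has at least $j-1$ nonzero entries. If $n[e]=0$, then $nx$ is integral, and $j-1\le\|nx\|^2\le n^2$.
\end{proof}

\section{Knots from triangulations}\label{sect:knots}

Let $\mathcal T$ be a one-vertex triangulation of a rational homology sphere $Y$ with $t$ tetrahedra, and hence $t+1$ edges. Let $P$ be the dual spine and $\Gamma$ the dual graph. Note that $H_2(P;\mathbb Q)=0$.

A class $h\in H^1(Y;\R/\Z)$ is a function on the oriented edges of $\mathcal T$. The linking form identifies it with a class $a_h\in H_1(Y)$. Write $|x|$ for the distance from $x$ to $\Z$. Give the edges, faces and tetrahedra the \emph{weights}
$$w(e)=|h(e)|,\qquad w(f)=\tfrac12\sum_{e\subset f}w(e),\qquad w(\sigma)=\max_{f\subset\sigma}w(f).$$
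Sums over the edges of a simplex are taken with multiplicity.

Place the four vertices of $\sigma$ on the unit circle $\R/\Z$ so that their differences are given by $h$. If the convex hull of a face or of $\sigma$ misses the origin, its weight is the length of the shortest arc containing its vertices. Otherwise its weight is $\frac12$, and we call it \emph{pierced}. In both cases at least two faces of $\sigma$ have weight $w(\sigma)$. Define
$$\kappa(\sigma)=w(\sigma)+\tfrac12\sum_{e\subset\sigma}w(e),$$
\begin{equation}\label{eq:B}
B(h)=\sum_\sigma\kappa(\sigma)-2\max_T\sum_{f\in T}w(f)-\sum_ew(e),
\end{equation}
where $T$ runs over the spanning trees of $\Gamma$.

\begin{prop}\label{prop:knot}
Let $b(h)$ be the number of tetrahedra having an edge of weight $\frac12$. Then $\Theta(a_h)\le B(h)+O(b(h))$, with an absolute implied constant.
\end{prop}

\begin{proof}
Let $n$ be the order of $h$. We consider links $L$ together with oriented surfaces $F$ that have $n$ coherent sheets along each component. Call $|L|-\chi(F)/n$ the \emph{cost} of the pair. Suppose that $L$ is a knot and $F$ has no closed components. Then the cost is nonnegative, and passing to the best component of $F$ shows that $\Theta([L])$ is at most the cost. Assume first that $b(h)=0$.

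\emph{A link.} Place the vertices of each tetrahedron at $n$th roots of unity as above, and extend affinely to a map to $\mathbb C$. On common faces these maps agree up to $n$th roots of unity, so their $n$th powers define a map $Y\to\mathbb C$. Its zero set $L$ is a link, which crosses each pierced tetrahedron in a segment joining its two pierced faces. Let $F$ be the preimage of the negative real axis.

The surface $F$ meets each edge $e$ in $nw(e)$ points of the same sign, so $[L]=\pm a_h$. It meets an unpierced face in $nw(f)$ arcs and an unpierced tetrahedron in $nw(\sigma)$ discs. A pierced face contributes $n$ vertices and $n$ arcs. A pierced tetrahedron contributes $n$ arcs along $L$ and $n$ discs. There are equally many pierced faces and pierced tetrahedra, so
\begin{equation}\label{eq:chi}
\chi(F)/n=\sum_ew(e)-\sum_fw(f)+\sum_\sigma w(\sigma).
\end{equation}
A closed component of $F$ would define a nonzero integral $2$--cycle in $P$, so there are none.

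\emph{Two moves.}
\begin{enumerate}
\item[(i)] Given $k\le n$ parallel, coherently oriented sheets, remove a small disc from each. Attach them, together with $n-k$ new discs, to a new unknotted component of the link. This changes $\chi$ by $n-2k$ and raises the cost by $2k/n$.
\item[(ii)] Suppose that $k$ parallel rectangles in $F$ follow a band joining two different components. Perform the band sum, cutting these rectangles and joining the other $n-k$ sheets by bands. This changes $\chi$ by $2k-n$ and lowers the cost by $2k/n$.
\end{enumerate}
Neither move changes $[L]$ or creates closed components.

\emph{A knot.} In each unpierced tetrahedron, all $nw(\sigma)$ sheets cross an edge of largest weight. Apply (i) to them near that edge. Now every tetrahedron contains one piece of the link, and every sheet in it is a disc reaching that piece.

Let $T$ be a spanning tree of maximal weight. It contains all but one of the faces crossed by each component of $L$. For each unpierced face $f\in T$, the $nw(f)$ sheets crossing $f$ contain parallel rectangles joining the pieces of the link on its two sides.

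These bands can be chosen disjoint. In an unpierced tetrahedron the sheets are normal triangles of two types with quadrilaterals between them, so the faces occur in the same cyclic order around all the holes. At most two bands enter a pierced tetrahedron. The sheets that meet both of the corresponding faces are consecutive, so they meet them in the same order.

Apply (ii) to every band. Since $T$ is a tree, each band joins different components, and the result is a knot. The number $|L|$ equals the number of pierced tetrahedra minus the number of pierced faces in $T$. So the final cost is
$$-\chi(F)/n+2\sum_\sigma w(\sigma)-2\sum_{f\in T}w(f).$$
By \eqref{eq:chi} and the identity $\sum_fw(f)=\frac12\sum_\sigma\sum_{e\subset\sigma}w(e)$, this equals $B(h)$.

\emph{Edges of weight $\frac12$.} Map each such edge along either half of the circle. Each face again carries at most one zero and at most $n$ arcs. In each of the $b(h)$ affected tetrahedra, join the zeros in pairs by arcs just inside the boundary. Take the oriented sum of a collar on the boundary pattern with $n$ copies of a bridge disc for each arc. Cap off the remaining curves by discs and discard any spheres. This changes $\chi$ by $O(n)$ per tetrahedron.

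Use the bands above only between unaffected tetrahedra, skipping any band whose ends already lie on the same component. Only $O(b(h))$ bands are lost. The remaining $O(b(h))$ components can be joined through the affected tetrahedra by bands that each cross $O(n)$ sheets. Each of these costs $O(1)$.
\end{proof}

\section{Averaging over homology classes}\label{sect:avg}

Fix a large integer $R$. The \emph{order} of a loop $x$ with respect to a subgroup $H\subset H^1(Y;\R/\Z)$ is the size of $\{h(x):h\in H\}$. An edge is \emph{null} if its order is $1$, \emph{generic} if its order exceeds $R$, and \emph{intermediate} otherwise.

Consider the subgroups $(R!)^iH^1(Y;\R/\Z)$ for $0\le i<R$. An edge that is intermediate for one of them is null for all later ones. The degrees of the edges add up to $6t$. So we may take $H$ to be one of these subgroups for which the intermediate edges have total degree at most $6t/R$. A tetrahedron with an intermediate edge is \emph{bad}, and there are at most $6t/R$ of these.

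Let $\E$ denote the average over $h\in H$. Then $\E\,b(h)=O(t/R)$. If $x$ has order $n$, then
\begin{equation}\label{eq:psi}
\E\,\psi(h(x))=\tfrac16(1-n^{-2}),\qquad\E\,|h(x)|=\tfrac14+O(n^{-2}).
\end{equation}
In the rest of this section we suppress errors of size $O(1/R)$ for each tetrahedron and $O(1)$ for each bad one. They total $O(t/R)$. With this convention, a non-null edge has average weight $\frac14$, and a face without null edges has average weight $\frac38$.

\begin{lem}\label{lem:local}
If $\sigma$ has no null edges and $f_1,f_2$ are two of its faces, then
$$\E\,w(\sigma)\le\E\max\{w(f_1),w(f_2)\}+\tfrac1{24}.$$
\end{lem}

\begin{proof}
Let $\theta_1,\dots,\theta_4$ be the positions of the vertices, with $f_i$ opposite vertex $i$. Put $x=\theta_1-\theta_4$ and $y=\theta_2-\theta_4$. These are edges of $f_3$, and they lie in $f_2$ and $f_1$ respectively. If $w(\sigma)>\max\{w(f_1),w(f_2)\}$, then $w(\sigma)=w(f_3)=w(f_4)$. So in all cases
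$$w(\sigma)-\max\{w(f_1),w(f_2)\}\le w(f_3)-\max\{|x|,|y|\}.$$
The right side equals $\frac12(|x-y|-|x|-|y|)+\min\{|x|,|y|\}$. Checking the case $0\le y\le x\le\frac12$ gives the identity
$$\min\{|x|,|y|\}=\psi(x)+\psi(y)-\tfrac12\psi(x+y)-\tfrac12\psi(x-y).$$
So the average is $-\frac18+\frac16=\frac1{24}$, provided that $x+y$ has large order.

Using $f_4$ in place of $f_3$ changes $x+y$ by $2(\theta_4-\theta_3)$, which has order greater than $R/2$. For one of the two choices, $x+y$ therefore has order greater than $\sqrt{R/2}$.
\end{proof}

Being joined by a null edge is an equivalence relation on the vertices of a tetrahedron. So a tetrahedron has $i$ null edges for some $i\in\{0,1,2,3,6\}$. We say that it has \emph{type} $i$, and we let $t_i$ be the number of tetrahedra of type $i$.

The faces without null edges form a subgraph of $\Gamma$ in which tetrahedra of type $0$ have valence four and those of type $1$ have valence two. We call its components \emph{clusters}. In a tetrahedron of type $1$, the two faces without null edges have weight $w(\sigma)$ for every $h$. The other two faces are its \emph{exits}.

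\begin{lem}\label{lem:cluster}
Let $K$ be a cluster with $v$ tetrahedra of type $0$ and $j$ of type $1$. Then
$$\E\Big(\sum_{\sigma\in K}\kappa(\sigma)-2\max_T\sum_{f\in T}w(f)\Big)\le\frac{5v}{12}+\frac j4+\frac34,$$
where $T$ runs over the spanning trees of $K$.
\end{lem}

\begin{proof}
A tetrahedron of type $1$ has $\E\,\kappa=1$. Suppressing it from the graph removes one tree edge of average weight $\frac38$, so its net contribution is $\frac14$. If $v=0$, one tetrahedron is left over, and the lemma follows. We may therefore assume that $j=0$, so that $K$ is $4$--regular and $\E\,\kappa(\sigma)=\frac34+\E\,w(\sigma)$.

At a vertex with a loop, two faces have the same weight. Lemma~\ref{lem:local} then gives $\E\,w(\sigma)\le\frac38+\frac1{24}$. This settles the case $v=1$.

Now let $v\ge2$, and root the block tree of $K$. Every cut vertex divides its four edges into two pairs. Order the vertices of each block other than a loop so that every vertex but the first has an earlier neighbour and every vertex but the last has a later one. Such an order exists with any prescribed first vertex \cite{LEC}. Outside the root block, start at the cut vertex leading to the root. If the root block is a loop, reroot at another block first.

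A \emph{slot} is a nonempty set consisting of all the earlier edges, or of all the later edges, at one vertex of one block. There are $2(v-1)$ slots. Choosing the heaviest edge from each earlier slot gives a spanning tree, and so does choosing the heaviest edge from each later slot. Each slot contributes at least $\frac38$ on average.

Every vertex $\sigma$ has a slot contributing at least $\E\,w(\sigma)-\frac1{24}$. If $\sigma$ has a loop, any slot will do. Otherwise $\sigma$ has valence four in one block or is the first vertex of a block. It then has a slot with at least two edges, and Lemma~\ref{lem:local} applies. So the two trees have total average weight at least
$$\sum_\sigma\big(\E\,w(\sigma)-\tfrac1{24}\big)+\tfrac38(v-2).$$
Subtracting this from $\sum_\sigma\E\,\kappa(\sigma)$ leaves $\frac{5v}{12}+\frac34$.
\end{proof}

\begin{prop}\label{prop:avg}
Let $N_0$ be the number of null edges and $N_1$ the number of clusters. Then
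$$\E\,B\le\frac{t_0}6-\frac{t_3}8-\frac{t_6}4+\frac{N_0+N_1}4+O\Big(\frac t{\log R}\Big).$$
\end{prop}

\begin{proof}
Delete from $\Gamma$ the tetrahedra of type $6$ and the faces all of whose edges are null. Suppose that $N_2$ components remain. In each component, contract the clusters and choose a rooted spanning tree. Every node other than the root is attached by a face of average weight $\frac14$, which contributes $-\frac12$ to \eqref{eq:B}.

Tetrahedra of types $2$ and $3$ have $\E\,\kappa=\frac34$ and $\frac58$. The last sum in \eqref{eq:B} has average $(t+1-N_0)/4$. Together with Lemma~\ref{lem:cluster}, this gives
$$\E\,B\le\frac{5t_0}{12}+\frac{t_1+t_2}4+\frac{t_3}8+\frac{N_1}4+\frac{N_2}2-\frac{t+1-N_0}4+O(t/R).$$

It remains to bound $N_2$. The restriction of a cocycle to the edges of one component is again a cocycle. So $H^1(Y;\R/\Z)$ contains a direct sum with one summand of order greater than $R$ for each component that has a generic edge. The group $H_1(Y)$ has a presentation with $t+1$ generators and relations of length three, so $|H_1(Y)|\le3^{t+1}$. Every other component contains a bad tetrahedron. Hence $N_2=O(t/\log R)$.
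\end{proof}

If there are no null edges, the bound is already $t/6$ up to the error term. The next section shows that null edges do not spoil it.

\section{Null edges in minimal triangulations}\label{sect:null}

Let $Y$ be irreducible and let $\mathcal T$ be a minimal triangulation. Fix a large integer $M$. Since finitely many manifolds can be absorbed into the constant $m$, we assume that $t\ge M+2$. We use the following facts.
\begin{enumerate}
\item[(a)] $\mathcal T$ has one vertex, and no edge bounds an embedded disc \cite[Theorem 6.1 and Proposition 5.3]{JR}.
\item[(b)] Every edge has degree at least three. An edge of degree three is the interior edge of an embedded two-tetrahedron layered solid torus. There it represents twice the core, and the boundary edges represent $1$, $3$ and $4$ times the core \cite[Propositions 8 and 9]{JRT}.
\item[(c)] Every almost simple spine of $Y$, or of $Y$ with several punctures, has at least $t$ true vertices \cite{Mat}.
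\end{enumerate}

Let $W$ be a set of tetrahedra that is connected in $\Gamma$. Take the frontier of a neighbourhood of their union outside a ball around the vertex, and cap it off by disjoint discs in that ball. We obtain a closed surface $S_W$ bounding a connected submanifold $U_W$. These submanifolds can be chosen disjoint for disjoint sets $W$.

The intersection $S_W\cap P$ is a trivalent graph whose complementary regions are discs. It has one vertex for each face leaving $W$. It has one edge for each maximal run of the boundary of a $2$--cell of $P$ through $W$, apart from cells lying entirely in $U_W$. Suppose an edge of this graph has the same region on both sides. Then the dual loop on $S_W$ is isotopic to an edge of $\mathcal T$, and by (a) it does not bound a disc.

\begin{lem}\label{lem:sphere}
No spherical component of $S_W$ has exactly two vertices. If a spherical component has four vertices, then one of its sides contains at most one vertex of $P$.
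\end{lem}

\begin{proof}
By the preceding remark, the graph on such a sphere has no bridge. So it is a theta graph, the complete graph on four vertices, or a square with two opposite sides doubled. In each case it bounds a simple polyhedron in the ball whose complement has one ball for each region. This polyhedron has one true vertex for the complete graph and none otherwise.

The sphere bounds a ball in $Y$. Substituting this polyhedron for the part of $P$ in that ball gives a spine of a punctured copy of $Y$. Both sides of the sphere contain vertices of $P$, so the claim follows from (c).
\end{proof}

Call a cluster $K$ \emph{exceptional} in any of the following cases:
\begin{itemize}
\item it has more than $M$ tetrahedra;
\item it contains a bad tetrahedron;
\item $S_K$ is a torus, but $U_K$ is not a solid torus and does not lie in a ball.
\end{itemize}
In the last case, either $S_K$ is incompressible, or the complement of $U_K$ is a solid torus or lies in a ball. In the second situation no other cluster is of this kind. So there are at most $t/M+6t/R+\tau(Y)+1$ exceptional clusters.

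Let $Q_K$ be the part of $P\cap U_K$ dual to non-null edges. Every face leaving $K$ has exactly one null edge. So $S_K\cap P$ consists of the disjoint circles $\partial Q_K$ together with some \emph{null arcs}.

Clusters with at most $M$ tetrahedra give only finitely many pairs $(U_K,Q_K)$. We take $R\ge M^2$ so large that it exceeds the divisibility of every such circle in $H_1(U_K)$ and in $H_1(Q_K)$ modulo torsion, whenever the circle has infinite order there.

\begin{lem}\label{lem:short}
Let $K$ be a non-exceptional cluster with at most two tetrahedra of type $1$. Then it has exactly two, all four exits leave $K$, and one of the following holds.
\begin{enumerate}
\item[(I)] $S_K$ consists of two tori. Each contains the two exits of one tetrahedron.
\item[(II)] $S_K$ is a torus and $\partial Q_K$ is a single circle $\gamma$. This circle bounds a disc in $U_K$ and vanishes in $H_1(Q_K;\mathbb Q)$.
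\end{enumerate}
\end{lem}

\begin{proof}
The graph on $S_K$ has two or four vertices. By an Euler characteristic count and Lemma~\ref{lem:sphere}, every component of $S_K$ is a torus. If there are two components, we have (I). Assume there is one. It has one region if there are two vertices, and two regions if there are four. In particular, $\partial Q_K$ has at most two circles.

Suppose that one of the circles, $\gamma$, is essential. We claim that some loop in $S_K$ has order greater than $R$. If $\gamma$ is the only essential circle, take a loop crossing it once. Up to sign, $h$ has the same value on this loop as on the edges dual to $\gamma$, which are generic.

If there are two essential circles, each complementary annulus contains one null arc. Let $v_0v_1v_2v_3$ be the tetrahedron corresponding to one of these arcs, with $v_0v_1$ null. The path $v_2v_0v_3$ is dual to a loop crossing both circles, and $h$ has the same value on it as on the generic edge $v_2v_3$. This proves the claim.

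It follows that $U_K$ does not lie in a ball, so it is a solid torus. A push-off of $\gamma$ crosses only null arcs, so $h(\gamma)=0$ for all $h\in H$. If $\gamma$ had nonzero winding number, every loop in $U_K$ would have order at most $R$. So $\gamma$ is a meridian.

Now any simple loop in $S_K$ disjoint from $\gamma$ bounds a disc in $U_K$. Hence no null arc has the same region on both sides. So there are two regions, and $\partial Q_K$ does not separate the torus. Thus $\partial Q_K=\gamma$.

If no circle is essential, then each one separates. Again there are two regions and one circle $\gamma$, and $\gamma$ bounds a disc.

Finally, each $h\in H$ defines an $\R/\Z$--chain on $Q_K$ with boundary $h(e)\gamma$, for a generic edge $e$. If $\gamma$ had infinite order in $H_1(Q_K)$, then $e$ would have order at most $R$.
\end{proof}

\begin{lem}\label{lem:cap}
In bounding $\E\,\Theta(a_h)$ by Propositions~\ref{prop:knot} and~\ref{prop:avg}, clusters of kind {\rm(II)} may be omitted from $N_1$, at the price of an error $O(t/M)$.
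\end{lem}

\begin{proof}
Isotope the surface $F$ of Proposition~\ref{prop:knot} into a neighbourhood of $P$, before applying the moves. It meets $S_K$ in parallel copies of $\gamma$. Replace $F\cap U_K$ by parallel discs and delete $L\cap U_K$. We skip this step when an edge of $K$ has weight $\frac12$. That happens with probability $O(M/R)=O(1/M)$, which accounts for the error.

The class $[L]$ does not change. Indeed, $n[L\cap U_K]$ is a multiple of $[\gamma]=0$ in $H_1(U_K)$, and $U_K$ is a solid torus or lies in a ball. No closed components appear either. If one did, we could replace each of its new discs by a rational chain in $Q_K$ bounded by $\gamma$, and get a nonzero class in $H_2(P;\mathbb Q)$.

The new discs have four exits, so they enter \eqref{eq:B} exactly as a tetrahedron of type $2$ does, with net contribution $\frac14$. Suppose that $K$ has $v$ tetrahedra of type $0$ and that $s$ whole $2$--cells lie in $Q_K$. In Proposition~\ref{prop:avg}, the cluster and these cells were charged
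$$\frac{5v}{12}+\frac24+\frac14-\frac s4.$$
Since $H_2(Q_K;\mathbb Q)=0$, we have $s-v=\chi(Q_K)\le1$. So the old charge is at least $\frac12$, and we have saved the $\frac14$ that $K$ contributed through $N_1$.
\end{proof}

\begin{lem}\label{lem:ring}
Two tetrahedra belonging to clusters of kind {\rm(I)} cannot be consecutive around a null edge.
\end{lem}

\begin{proof}
Suppose they are, with exits $f_1,f_2$ and $f_2,f_3$. Since the null edge has degree at least three, $f_1\ne f_3$. The two tori cut off disjoint sets of tetrahedra $W_1$ and $W_2$. The faces leaving $W_1$ are $f_1,f_2$, and those leaving $W_2$ are $f_2,f_3$.

A theta graph fills an oriented torus if its edges have the same cyclic order at both vertices. It fills a sphere if the orders are opposite. The outward normals of $W_1$ and $W_2$ are opposite at $f_2$. So the theta graph on $S_{W_1\cup W_2}$, obtained by concatenating runs, has opposite orders at $f_1$ and $f_3$. This contradicts Lemma~\ref{lem:sphere}.
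\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N_1'$ count the clusters that are neither exceptional nor of kind (II). We claim that
\begin{equation}\label{eq:count}
3N_0+3N_1'\le2t_1+2t_2+\tfrac72t_3+5t_6+O(t/R).
\end{equation}
Give each tetrahedron the amount shown on the right. A cluster with at least three tetrahedra of type $1$ takes $1$ from each of three of them. A cluster of kind (I) takes $\frac32$ from each of its two. By Lemma~\ref{lem:short}, every cluster counted by $N_1'$ has now received $3$.

Each tetrahedron passes what is left to its null edges. Consider a null edge of degree three. By (b), either its two tetrahedra are bad or both have type $6$. The first case goes into the error term. In the second, the edge takes $1$ at each of its three corners. By (b), a tetrahedron has at most two corners at edges of degree three. So the corners at the other null edges can be given at least the following amounts:
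\begin{center}
\begin{tabular}{c|ccccc}
type & $1$, kind (I) & $1$, otherwise & $2$ & $3$ & $6$\\ \hline
amount & $1/2$ & $1$ & $1$ & $7/6$ & $3/4$
\end{tabular}
\end{center}

Let $e$ be a null edge of degree at least four. Call a face null if all its edges are null.
\begin{itemize}
\item If no face around $e$ is null, its corners have type $1$ or $2$. By Lemma~\ref{lem:ring} they give at least $\frac34$ on average.
\item If every face around $e$ is null, each corner gives at least $\frac34$.
\item Otherwise $e$ has at least two corners of type $3$, and it receives at least $\frac73+1$.
\end{itemize}
In each case $e$ receives at least $3$, which proves \eqref{eq:count}.

Divide \eqref{eq:count} by $12$ and combine it with Proposition~\ref{prop:knot}, Proposition~\ref{prop:avg} and Lemma~\ref{lem:cap}. We obtain
$$\E\,\Theta(a_h)\le\frac t6+O\Big(\frac tM+\frac t{\log R}+\tau(Y)+1\Big),$$
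with an absolute implied constant. The classes $a_h$ run over $kH_1(Y)$, where $k$ divides $(R!)^R$. Choose $M$ and then $R$ large in terms of $\epsilon$, and let $m$ be a large multiple of $(R!)^R$.
\end{proof}

\section{Dehn fillings}\label{sect:fill}

We first record the lower bound that both applications use.

\begin{lem}\label{lem:lower}
Let $L$, $N$ and $n$ be as in Theorem~\ref{thm:alt}. For every $k$, the average of $D$ over $kH_1(\Sigma(L))$ is at least $\frac n6-O(Nk^2\log n)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:order}, the $j$th crossing of a tangle has order at least $\sqrt{j-1}/k$ with respect to this subgroup. By Theorem~\ref{thm:formula} and \eqref{eq:psi}, it contributes at least $\frac16-\frac{k^2}{6(j-1)}$ when $j\ge2$. Now sum over the crossings.
\end{proof}

Dehn filling does not raise Heegaard genus. Moreover, for irreducible manifolds $\tau$ is bounded in terms of the Heegaard genus \cite{ES}. So $\tau$ is bounded on the irreducible fillings of any fixed manifold.

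\begin{proof}[Proof of Theorem~\ref{thm:alt}]
The covers $\Sigma(L)$ are Dehn fillings of finitely many manifolds, namely the covers of the complements of the tangles. Fix triangulations of these with two triangles on each boundary torus. Adding a crossing to a rational tangle is one step in the Farey tessellation, so it costs one tetrahedron in a layered solid torus \cite{JRlay}. Hence $c(\Sigma(L))\le n+O_N(1)$.

The manifold $\Sigma(L)$ is a rational homology sphere, and it is irreducible because $L$ is prime and non-split \cite{KT}. Theorem~\ref{thm:main}, inequality \eqref{eq:NW} and Lemma~\ref{lem:lower} give
$$(1+\epsilon)\,c(\Sigma(L))\ge n-O_{N,\epsilon}(\log n)$$
for every $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
After passing to the mirror if necessary, we may assume that the slope is positive. Put $Y=S^3_{p/q}(K)$ and $S=S(p,q)$. Since $p\le2^S$, we have $S\to\infty$ as $p\to\infty$. Attaching a layered solid torus to a fixed triangulation of the exterior gives $c(Y)\le S+O_K(1)$.

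By \cite{GL}, $Y$ is irreducible for all but finitely many slopes. Ni and Wu \cite[Proposition 1.6]{NW2} showed that, under the standard affine identifications of Spin$^c$ structures with $\Z/p\Z$,
$$0\le d(L(p,q),i)-d(Y,i)\le2V_0(K),$$
where $V_0(K)$ depends only on $K$. So the functions $D$ for $Y$ and for $L(p,q)$ differ by at most $2V_0(K)$, under an isomorphism of first homology groups.

The lens space is the branched double cover of a two-bridge link, whose reduced alternating diagram is the closure of one rational tangle with $S$ crossings. Theorem~\ref{thm:main}, inequality \eqref{eq:NW} and Lemma~\ref{lem:lower} now give
$$(1+\epsilon)\,c(Y)\ge S-O_{K,\epsilon}(\log S)$$
for every $\epsilon>0$.
\end{proof}

\end{document}
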